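\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lk}{\mathcal{L}_k}
\newcommand{\Dk}{\mathcal{D}_k}
\newcommand{\Rk}{\mathcal{R}_k}
\newcommand{\Qm}{\widetilde{Q}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Partial regularity of the 3D Navier--Stokes equations with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Caffarelli--Kohn--Nirenberg partial regularity theorem and the
Escauriaza--Seregin--\v{S}ver\'ak $L^3$ criterion for the 3D Navier--Stokes
equations with Stratonovich transport noise of arbitrary strength. The noise may
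be of Lie transport type, or of Kraichnan type with any positive H\"older
exponent. Suitable weak solutions exist for all data of finite energy, and almost
surely their singular set in space-time has zero one-dimensional parabolic
Hausdorff measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper carries two theorems on deterministic viscous flow in three dimensions
over to fluids that are advected by noise. One is the theorem of Caffarelli, Kohn
and Nirenberg \cite{CKN}, which confines the singularities of a suitable weak
solution to a set of zero one-dimensional measure in space-time. The other is the
theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}, by which no singularity
forms while the velocity stays bounded in $L^3$. Both turn out to hold almost
surely, and the regularity criteria keep exactly their deterministic form.

\medskip\paragraph{\bf Stochastic Navier--Stokes equations.}
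Unresolved eddies are often modelled by adding a random field
$\sum_k\xi_k(x)\circ dB^k_t$ to the velocity that moves the fluid particles. Here
the $\xi_k$ are prescribed divergence-free fields and the $B^k$ are independent
Brownian motions. On the torus $\T$, with $\Pi$ the Leray projection, this leads to
\begin{equation}\label{strat}
du+\Pi(u\cdot\nabla u)\,dt+\sum_k\Pi\Lk u\circ dB^k_t+\sum_k\Pi g_k(x,u)\,dB^k_t
=\Delta u\,dt,
\end{equation}
where $\Lk u=\xi_k\cdot\nabla u+A_ku$. The choice $A_k=(\nabla\xi_k)^T$ makes $\Lk$
the Lie derivative of the circulation one-form, and gives the viscous version of
Holm's model \cite{Holm}. The choice $A_k=0$ gives a noise that conserves energy.
It includes Kraichnan's ensembles \cite{Kra}, which are only H\"older continuous in
space. The terms $g_k$ allow for an additive or multiplicative random force.

Global weak solutions of equations of this kind have long been available
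\cite{FG,MR}, but much less is known about their singularities. For additive
noise, Flandoli and Romito \cite{FR} proved partial regularity by subtracting the
solution of the stochastic Stokes system and then working path by path; see also
\cite{Ro}. This subtraction does not remove a noise that depends on $\nabla u$.
Chen and Dong \cite{CD} constructed martingale solutions with a local energy
inequality for multiplicative forcing. The result closest to ours is due to
Agresti \cite{Ag1}. He extended the Leray--Scheffer bound \cite{Le,Sch}, that the
singular \emph{times} have zero $\frac12$-dimensional measure, to Kraichnan and Lie
transport noise. That bound does not locate singularities in space. Blow-up
criteria of Serrin type were proved by Agresti and Veraar \cite{AV}, without the
endpoint $L^\infty_tL^3_x$. In another direction, a specially designed noise can
suppress blow-up with high probability in these and related equations
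\cite{FL,Ag2,ABL}. Our concern is with an arbitrary given noise and with statements
of probability one. To our knowledge, neither partial regularity in space-time nor
the endpoint criterion was known for non-constant transport noise, even when the
$\xi_k$ are smooth.

\medskip\paragraph{\bf Main results.}
We assume that $(\xi_k)$ is H\"older continuous with some exponent $\alpha>0$, that
$(A_k)$ is bounded, and that $(g_k)$ is Lipschitz in $u$. No smallness is required.
Full statements are in Subsection \ref{s:statement}.

\begin{theorem}[Existence and partial regularity]
For every divergence-free $u_0\in L^2$ and every $T>0$, equation \eqref{strat} has a
suitable martingale solution on $[0,T]$. Every suitable solution is almost surely
locally H\"older continuous outside a relatively closed subset of $(0,T)\times\T$
whose one-dimensional parabolic Hausdorff measure is zero.
\end{theorem}

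\begin{theorem}[Endpoint criterion for blow up]
Let $u$ be a suitable solution. Almost surely, at every time $t_0>0$,
\[
\limsup_{t\uparrow t_0}\|u(t)\|_{L^\infty}=\infty
\quad\Longrightarrow\quad
\limsup_{t\uparrow t_0}\|u(t)\|_{L^3}=\infty .
\]
\end{theorem}

The starting point is the observation on which Crisan, Flandoli and Holm \cite{CFH}
based their theory of the stochastic Euler equations. Since $\Lk+\Lk^*$ has order
zero, the leading parts of the Stratonovich correction
$\langle\Lk^2f,f\rangle$ and of the quadratic variation $\langle\Lk f,\Lk f\rangle$
cancel. (As noted in \cite{CFH}, estimates of this type also occur in work of
Gy\"ongy and Krylov.) We show that the cancellation survives both a cut-off
function and the pressure. As a result the local energy balance is stable under
weak limits. Moreover, if the cut-off moves with the noise frozen at one point, all
the remaining noise terms at scale $r$ gain a positive power of $r$. This gain pays
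for bounding the stochastic integrals on all small cylinders at once, after which
the argument is pathwise. It closes with a logarithmic Gr\"onwall estimate, as does
the blow-up criterion of \cite{CFH}, with the scale in the role of time. No
stochastic flow is used, so the noise may be rough.

Several other ingredients are borrowed. Brownian shifts that remove a constant
gradient noise are standard in Krylov's theory \cite{Kry}. Cylinders that follow a
flow were used by Vasseur \cite{Va}. Testing the local energy inequality with a
backward heat kernel comes from \cite{Sch,CKN}, and our one-step form of it follows
Kukavica \cite{Kuk}. Exponential martingale inequalities enter the De Giorgi
iteration of \cite{HWW}. The blow-up argument for the $L^3$ criterion is that of
\cite{ESS}, whose deterministic uniqueness theorem we quote.

\medskip\paragraph{\bf Plan of the paper}
\begin{itemize}
\item Section \ref{s:two} contains the assumptions, the localised cancellation and
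the precise statements.
\item Section \ref{s:three} proves the main theorems.
\begin{itemize}
\item Subsection \ref{s:exist} constructs suitable solutions.
\item Subsection \ref{s:cyl} introduces moving cylinders and states the estimates
that hold on them.
\item Subsections \ref{s:ckn} and \ref{s:ess} deduce the two regularity criteria.
\end{itemize}
\item Section \ref{s:four} proves the estimates that were postponed.
\begin{itemize}
\item Subsections \ref{s:noise}--\ref{s:nonlocal} control the noise and the pressure.
\item Subsections \ref{s:decay}--\ref{s:rescale} treat the decay of the local
energy, H\"older continuity and rescaled solutions.
\item Subsection \ref{s:cancel} verifies the cancellation identities.
\end{itemize}
\end{itemize}

\section{Assumptions and main results}\label{s:two}

\subsection{Setting and notation}

We fix $T<\infty$. The viscosity has been set to one, which can always be arranged
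by rescaling $t$ and $u$. On $\T=\R^3/\mathbb Z^3$ we write $|x-y|$ for the distance
and $B(x,\rho)$ for the open ball, which is all of $\T$ when $\rho\ge1$. For
$z=(t_0,x_0)$ let
\[
Q(z,\rho)=(t_0-\rho^2,t_0+\rho^2)\times B(x_0,\rho).
\]
The parabolic Hausdorff measure $\mathcal P^1(S)$ is the limit, as $h\to0$, of the
infimum of $\sum_i\rho_i$ over all covers of $S$ by cylinders $Q(z_i,\rho_i)$ with
$\rho_i\le h$. A \emph{dyadic} number is one of the form $2^{-j}$, $j\ge1$.

The bracket $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. We use the conventions
$\dv(v\otimes w)_i=\partial_j(v_iw_j)$ and $\Pi=I-\nabla\Delta^{-1}\dv$. For a
sequence $f=(f_k)$ we put $|f|^2=\sum_k|f_k|^2$, and norms of sequences of functions
are $\ell^2$-valued norms.

We suppose that, for each $k$, one of $\Lk$ and $g_k$ vanishes. Thus the transport
and the force are driven by independent noises. With
\[
G_k=\Pi\big(\Lk u+g_k(u)\big),\qquad p=-\Delta^{-1}\dv\dv(u\otimes u),
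\]
the It\^o form of \eqref{strat}, which we take as its definition, is
\begin{equation}\label{ito}
du=\Big(\Delta u-\dv(u\otimes u)-\nabla p+\frac12\sum_k\Pi\Lk G_k\Big)dt
-\sum_kG_k\,dB^k_t,\qquad u(0)=u_0 .
\end{equation}
Here $\Lk G_k$ means $\dv(G_k\otimes\xi_k)+A_kG_k$.

\subsection{Assumptions on the noise and the localised cancellation}

The vector fields $\xi_k$, the matrix fields $A_k$ and the maps
$g_k:\T\times\R^3\to\R^3$ are deterministic and Borel. We assume that $\dv\xi_k=0$
and that, for some $\alpha\in(0,1]$ and $\Lambda<\infty$,
\begin{equation}\label{hyp}
\begin{gathered}
|\xi(x)|+|A(x)|+|g(x,0)|\le\Lambda,\\
|\xi(x)-\xi(y)|\le\Lambda|x-y|^\alpha,\qquad |g(x,v)-g(x,w)|\le\Lambda|v-w| .
\end{gathered}
\end{equation}
Lie transport noise satisfies \eqref{hyp} if
$\sum_k\|\xi_k\|_{W^{1,\infty}}^2<\infty$, hence under the assumptions of \cite{CFH}.
So does the Kraichnan noise, whose sine and cosine modes of wave number $n$ have
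amplitude $|n|^{-3/2-\alpha}$, for every $\alpha\in(0,1)$.

Let $u\in H^1$ be divergence free, and set $S_k=A_k+A_k^T$, so that
$\Lk^*=-\Lk+S_k$. The noise generates the pressures
\[
q_k=\Delta^{-1}\dv\big(\Lk u+g_k(u)\big),\qquad
\varpi=\Delta^{-1}\dv\sum_k\Lk G_k .
\]
Since $\xi_k\cdot\nabla u=\dv(u\otimes\xi_k)$, the map $u\mapsto q$ is Lipschitz in
$L^2$, and
\begin{equation}\label{basic}
\|q\|_{L^2}+\|G\|_{H^{-1}}\le C(1+\|u\|_{L^2}),\qquad
\|G\|_{L^2}+\|\varpi\|_{L^2}\le C(1+\|u\|_{H^1}).
\end{equation}
For a smooth function $\phi$, the noise contributes to the drift of
$\int\phi|u|^2$ the quantity
\begin{equation}\label{defN}
\mathcal N(u;\phi)=\sum_k\Big(\langle\Pi\Lk G_k,\phi u\rangle
+\langle G_k,\phi G_k\rangle\Big).
\end{equation}
Each of its two terms is quadratic in $\nabla u$. We show in Subsection
\ref{s:cancel} that
\begin{align}
\mathcal N(u;\phi)&=\int\varpi\,u\cdot\nabla\phi
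+\sum_k\int G_k\cdot\Big(q_k\nabla\phi-(\xi_k\cdot\nabla\phi)u
+\phi S_ku+\phi g_k(u)\Big),\label{canc1}\\
2\langle G_k,\phi u\rangle&=\int\Big(2q_k\,u\cdot\nabla\phi
-|u|^2\xi_k\cdot\nabla\phi+\phi\,u\cdot S_ku+2\phi\,u\cdot g_k(u)\Big).\label{canc2}
\end{align}
Thus $\nabla u$ enters \eqref{canc1} only linearly, and does not enter
\eqref{canc2} at all.

\subsection{Statement of the main results}\label{s:statement}

\begin{definition}[Suitable solution]\label{def}
Let $u_0\in L^2$ be divergence free. A suitable solution consists of a filtered
probability space satisfying the usual conditions, independent Brownian motions
$B^k$ for its filtration, a stopping time $\tau\le T$, an adapted divergence-free
process $u$, and an adapted finite random measure $\mu\ge0$ on $[0,\tau]\times\T$,
such that:

i) almost surely $u$ is weakly continuous from $[0,\tau]$ to $L^2$, belongs to
$L^2(0,\tau;H^1)$, and satisfies \eqref{ito} in $H^{-3}$;

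ii) for every $\phi\in C^\infty(\T)$, almost surely, for almost every $t<\tau$,
\begin{equation}\label{lei}
\begin{split}
\int\phi|u(t)|^2={}&\int\phi|u_0|^2-2\int_0^t\!\!\int\phi|\nabla u|^2
-\int_{[0,t]\times\T}\phi\,d\mu-2\sum_k\int_0^t\langle G_k,\phi u\rangle\,dB^k_s\\
&+\int_0^t\Big(\int|u|^2\Delta\phi+\int(|u|^2+2p)\,u\cdot\nabla\phi
+\mathcal N(u;\phi)\Big)ds .
\end{split}
\end{equation}
\end{definition}

Without noise, ii) is the local energy inequality of \cite{CKN}, written with its
defect measure.

\begin{definition}[Regular point]
Fix a path of $u$ and a number $T_*\in(0,\tau]$. A point $z\in(0,T_*]\times\T$ is
regular up to $T_*$ if it has a neighbourhood in $(0,T_*]\times\T$ on which $u$ is
H\"older continuous in $(t,x)$ and, for every $\beta<\alpha$, is $\beta$-H\"older in
$x$ uniformly in $t$. The singular set $\mathcal S$ consists of the points of
$(0,\tau)\times\T$ that are not regular up to $\tau$.
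\end{definition}

\begin{theorem}\label{t:exist}
Assume \eqref{hyp}. For every divergence-free $u_0\in L^2$ there is a suitable
solution with $\tau=T$.
\end{theorem}

\begin{theorem}\label{t:ckn}
Assume \eqref{hyp}. There is $\varepsilon_0=\varepsilon_0(\alpha,\Lambda)>0$ such
that every suitable solution has the following properties almost surely.

i) No point $z\in(0,\tau)\times\T$ with
\begin{equation}\label{crit}
\limsup_{\rho\to0}\frac1\rho\iint_{Q(z,\rho)}|\nabla u|^2\le\varepsilon_0
\end{equation}
belongs to $\mathcal S$.

ii) The set $\mathcal S$ is relatively closed and $\mathcal P^1(\mathcal S)=0$.
\end{theorem}

\begin{theorem}\label{t:ess}
Assume \eqref{hyp} and let $u$ be a suitable solution. Almost surely, for all
$0\le T_1<T_2\le\tau$ such that $u\in L^\infty(T_1,T_2;L^3)$, every point of
$(T_1,T_2]\times\T$ is regular up to $T_2$.
\end{theorem}

These statements contain the two theorems of the Introduction, the second by the
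compactness of $\T$. The exceptional event does not depend on $z$, $T_1$ or $T_2$,
so these may depend on the whole path. Projecting $\mathcal S$ onto the time axis
gives a set of zero $\frac12$-dimensional Hausdorff measure.

\begin{remark}
Theorem \ref{t:ess} is also a blow-up criterion for local strong solutions. Suppose
that $u$ solves \eqref{ito} up to stopping times $\tau_n\uparrow\tau\le T$, with paths
in $C_tL^2\cap L^2_tH^1\cap L^4_tL^4$ on each $[0,\tau_n]$. Its drift then lies in
$L^2_tH^{-1}$, so the It\^o formula and the bounds in Steps 1 and 2 of Subsection
\ref{s:exist} apply to $u$, uniformly in $n$. Hence $u$ extends weakly continuously
to $\tau$ and is suitable, with $\mu=0$.
\end{remark}

\section{Proofs of the main results}\label{s:three}

\subsection{Existence of suitable solutions}\label{s:exist}

\begin{proof}[Proof of Theorem \ref{t:exist}]
\textbf{Step 1} (approximation). Let $J_n$ be a standard mollifier at scale $1/n$.
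Let $\chi$ be Lipschitz with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Put $w_n(u)=\chi(\|u\|_{L^2}/n)J_nu$, and replace $u\otimes u$ by
$u\otimes w_n(u)$ in \eqref{ito} and in the definition of $p$. The map
$u\mapsto u\otimes w_n(u)$ is globally Lipschitz in $L^2$. Hence the new drift
$b_n$ is Lipschitz from $H^1$ to $H^{-1}$. By \eqref{canc1} with $\phi=1$,
\begin{equation}\label{coerc}
2\langle b_n(u),u\rangle+\|G(u)\|_{L^2}^2\le-\|\nabla u\|_{L^2}^2+C(1+\|u\|_{L^2}^2),
\end{equation}
with $C$ independent of $n$. The same identity holds for $u-v$, with
$g_k(u)-g_k(v)$ in place of $g_k(u)$, and gives
\[
2\langle b_n(u)-b_n(v),u-v\rangle+\|G(u)-G(v)\|_{L^2}^2\le C_n\|u-v\|_{L^2}^2 .
\]
These are the coercivity and monotonicity conditions of Krylov and Rozovskii
\cite{KR}. Their theorem gives a solution $u^n$ with paths in
$C([0,T];L^2)\cap L^2(0,T;H^1)$. Apply their It\^o formula for the squared $L^2$ norm
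to $(1+\phi)u^n$ and $(1-\phi)u^n$, and subtract. This shows that $u^n$ satisfies
\eqref{lei} with $\mu=0$ and with the flux $(|u|^2+2p)u$ replaced by
$|u^n|^2w_n(u^n)+2p^nu^n$.

\textbf{Step 2} (uniform bounds). By \eqref{canc2},
$\sum_k\langle G_k,u\rangle^2\le C(1+\|u\|_{L^2}^4)$. Together with \eqref{coerc}, the
Burkholder--Davis--Gundy and Gr\"onwall inequalities bound all moments of
\[
\sup_t\|u^n(t)\|_{L^2}+\|u^n\|_{L^2(0,T;H^1)}
\]
uniformly in $n$. The same then holds for the norm of the drift in
$L^2(0,T;H^{-3})$ and, by \eqref{basic}, for that of $G(u^n)$ in
$L^\infty(0,T;H^{-1})$. By Kolmogorov's criterion,
$\mathbb E\|u^n\|_{C^{1/3}([0,T];H^{-3})}$ is bounded too.

\textbf{Step 3} (compactness). By the Arzel\`a--Ascoli theorem and interpolation, the
laws of $u^n$ are tight in
\[
\mathcal X=C([0,T];H^{-1})\cap L^4(0,T;L^2)\cap L^3(0,T;L^3).
\]
The laws of $m^n=2|\nabla u^n|^2\,dt\,dx$ are tight in the Polish space of finite
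nonnegative measures on $[0,T]\times\T$. By the theorems of Prohorov and Skorokhod we
may pass to a subsequence and to a new probability space on which
$(u^n,m^n,B^n)\to(u,m,B)$ almost surely. Equality of laws preserves the identities of
Step 1. For every $t$, the increments of $B$ after $t$ are independent of the
restrictions of $u$, $m$ and $B$ to $[0,t)$, because this holds for every $n$. So the
$B^k$ are independent Brownian motions for the usual augmentation of the filtration
generated by these restrictions.

Fatou's lemma gives $\sup_t\|u(t)\|_{L^2}<\infty$, so $u$ is weakly continuous. The
masses of $m^n$ converge, so $u^n\rightharpoonup u$ in $L^2(0,T;H^1)$ almost surely. By
lower semicontinuity, $\mu:=m-2|\nabla u|^2\,dt\,dx$ is nonnegative.

\textbf{Step 4} (passage to the limit). We have $w_n(u^n)\to u$ in $L^3_{t,x}$ and
$p^n\to p$ in $L^{3/2}_{t,x}$, so the nonlinear terms converge. In \eqref{canc1},
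$G$ and $\varpi$ converge weakly in $L^2_{t,x}$, and the factors that multiply them
converge strongly. Therefore
\[
\int_0^t\mathcal N(u^n;\phi)\,ds\to\int_0^t\mathcal N(u;\phi)\,ds .
\]
By \eqref{canc2} and the convergence in $L^4(0,T;L^2)$, the integrands
$\langle G_k(u^n),\phi u^n\rangle$ converge in $L^2(0,T;\ell^2)$. So do
$\langle G_k(u^n),\psi\rangle$ for smooth $\psi$. When integrands converge in this
sense and the Brownian motions converge uniformly, the stochastic integrals converge
in probability in $L^2(0,T)$ \cite[Lemma 2.1]{DGT}. Finally,
$\int_{[0,t]\times\T}\phi\,dm^n\to\int_{[0,t]\times\T}\phi\,dm$ for all but countably
many $t$. We obtain \eqref{lei} and \eqref{ito} for almost every $t$, and the latter
for every $t$ by continuity.
\end{proof}

\subsection{Cylinders that move with the noise}\label{s:cyl}

From now on $u$ is a fixed suitable solution. Constants $C$ are deterministic and may
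depend on $\alpha$, $\Lambda$ and the exponent $\gamma$ below. Constants $C^*$ are
finite and may also depend on the path and on other fixed parameters, but never on
the radius.

Let $W_t(x)=\sum_k\xi_k(x)B^k_t$ for $t\in[0,T]$, extended as a constant in $t$ on
either side of this interval. This Gaussian field has a continuous version, see
\eqref{Whol}. Fix a \emph{horizon} $T_*\in(0,\tau]$, which need not be a stopping
time. For $z=(t_0,x_0)\in(0,T_*]\times\T$ define
\begin{gather*}
X_t=x_0+W_t(x_0)-W_{t_0}(x_0),\qquad I_\rho=(t_0-\rho^2,t_0+\rho^2)\cap(0,T_*),\\
\Qm_\rho=\Qm(z,\rho)=\{(t,x):t\in I_\rho,\ x\in B(X_t,\rho)\}.
\end{gather*}
The scale-invariant dissipation, energy and flux are
\begin{gather*}
d(\rho)=\rho^{-1/2}\|\nabla u\|_{L^2(\Qm_\rho)},\qquad
e(\rho)=d(\rho)+\rho^{-1/2}\operatorname*{ess\,sup}_{t\in I_\rho}
\|u(t)\|_{L^2(B(X_t,\rho))},\\
K(\rho)=\rho^{-2}\int_{I_\rho}\inf_{c\in\R}\int_{B(X_t,\rho)}
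\big||u|^2+2p-c\big|\,|u|\,dx\,dt .
\end{gather*}
To account for the nonlocal terms we use, for $\gamma\in(0,1)$, the envelopes
\[
D_\gamma(r)=\sup_{\rho\ge r}(r/\rho)^\gamma d(\rho),\qquad
E_\gamma(r)=r^\gamma+\sup_{\rho\ge r}(r/\rho)^\gamma e(\rho).
\]
We display $z$ in these quantities only when it varies. Note that $D_\gamma\le E_\gamma$,
that $r^{-\gamma}E_\gamma(r)$ is nonincreasing, and that $E_\gamma(r)\le C^*r^{-1/2}$ for
$r\le1$, uniformly in $z$ and $T_*$.

The next five statements are proved in Section \ref{s:four}. They hold on a single
event of probability one, simultaneously for all $z$ and $T_*$.

\begin{proposition}\label{p:decay}
Let $\gamma\in(0,1)$, $\delta=\frac14\min(\alpha,1-\gamma)$, and let $\theta\le\frac18$ be
dyadic. There is a random $r_*>0$, independent of $z$ and $T_*$, such that for all
dyadic $r\le r_*$ with $r^2<t_0$,
\begin{equation}\label{decay}
E_\gamma(\theta r)^2\le C_0\theta^{2\gamma}E_\gamma(r)^2
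+C_\theta\big(K(r)+r^\delta E_\gamma(r)^2\big).
\end{equation}
Here $C_0$ is absolute and $C_\theta$ depends only on $\theta,\gamma,\alpha,\Lambda$.
\end{proposition}

\begin{lemma}\label{l:flux}
For $r\le\frac18$ one has $K(r)\le CD_\gamma(r)E_\gamma(r)^2$.
\end{lemma}

After enlarging $C_\theta$, these two statements combine into
\begin{equation}\label{linear}
E_\gamma(\theta r)^2\le
\Big(C_0\theta^{2\gamma}+C_\theta\big(D_\gamma(r)+r^\delta\big)\Big)E_\gamma(r)^2 .
\end{equation}

\begin{proposition}\label{p:eps}
There are $\varepsilon_1=\varepsilon_1(\alpha,\Lambda)>0$ and a random $r_1>0$,
independent of $z$ and $T_*$, with the following property. If
$E_{1/2}(r)\le\varepsilon_1$ for one dyadic $r\le r_1$ with $r^2<t_0$, then $z$ is
regular up to $T_*$.
\end{proposition}

To compare moving cylinders with straight ones, set
\[
N_j(z)=1+2^j\sup_{|s|\le4^{-j}}|W_{t_0+s}(x_0)-W_{t_0}(x_0)|,
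\]
so that $\Qm(z,2^{-j})\subset Q(z,2^{-j}N_j)$. By the law of the iterated logarithm,
the $N_j$ are in general unbounded. Their averages, however, are bounded at every
point.

\begin{lemma}\label{l:osc}
$\displaystyle\limsup_{n\to\infty}\ \sup_z\frac1n\sum_{j=1}^nN_j(z)\le C(\alpha,\Lambda)$.
\end{lemma}

The last statement says that the noise disappears under rescaling in the moving
frame. For $s\le0$, $y\in\R^3$ and small $r$ put
\[
v_r(s,y)=r\,u\big(t_0+r^2s,\;X_{t_0+r^2s}+ry\big).
\]
Choose a countable subset of $C_c^\infty(\R^3;\R^3)$ that contains, for each integer
$R$, a $C^3$-dense subset of the fields supported in $\{|y|<R\}$. Let $\mathcal T$ be
the set of curls of its elements.

\begin{lemma}\label{l:rescale}
Suppose that $\sup_{r\le1}E_{1/2}(r)<\infty$ for the horizon $T_*=t_0$, and let
$\psi\in\mathcal T$. As $r\to0$ through dyadic values,
\begin{equation}\label{approxNS}
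\int\big(v_r(s_2)-v_r(s_1)\big)\cdot\psi
=\int_{s_1}^{s_2}\!\!\int\big(v_r\cdot\Delta\psi+v_r\otimes v_r:\nabla\psi\big)+o(1),
\end{equation}
uniformly for $s_1\le s_2\le0$ in bounded sets.
\end{lemma}

\subsection{Proof of the Caffarelli--Kohn--Nirenberg criterion}\label{s:ckn}

\begin{proof}[Proof of Theorem \ref{t:ckn}]
We take $T_*=\tau$ and $\gamma=\frac12$, and omit the subscript $\gamma$.

\textbf{Step 1} (the dissipation is small on average over scales). Let $z$ satisfy
\eqref{crit}. Since $2^{-j}N_j\to0$, there is $j_0$ such that
$d(2^{-j})^2\le2\varepsilon_0N_j\le 2\varepsilon_0N_j^2$ for $j\ge j_0$. Therefore
\[
D(2^{-j})\le C\sqrt{\varepsilon_0}\sum_{i=1}^j2^{-(j-i)/2}N_i+C^*2^{-j/2}.
\]
Summing over $j$ and using Lemma \ref{l:osc}, we obtain
\begin{equation}\label{avg}
\limsup_{n\to\infty}\frac1n\sum_{j=1}^nD(2^{-j})\le C\sqrt{\varepsilon_0}.
\end{equation}

\textbf{Step 2} (a Gr\"onwall estimate across scales). Fix $\theta=2^{-m}\le\frac18$ with
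$C_0\theta\le\frac18$. By \eqref{linear} and $\log(1+x)\le x$, for all large $l$,
\[
\log E(\theta^{l+1})^2\le\log E(\theta^l)^2-\log8
+8C_\theta\big(D(\theta^l)+\theta^{l\delta}\big).
\]
We sum over $l$ and use \eqref{avg} with $n=ml$. This gives
\[
\limsup_{l\to\infty}\frac1l\log E(\theta^l)^2\le-\log8+8C_\theta Cm\sqrt{\varepsilon_0}.
\]
Choose $\varepsilon_0(\alpha,\Lambda)$ so that the right side is negative. Then
$E(\theta^l)\to0$, and Proposition \ref{p:eps} proves i).

\textbf{Step 3} (covering). The regular set is open by definition. Let
$O\subset(0,\tau)\times\T$ be an open set containing $\mathcal S$. By i), each
$z\in\mathcal S$ is the centre of arbitrarily small cylinders $Q(z,\rho)\subset O$ with
$\varepsilon_0\rho<\iint_{Q(z,\rho)}|\nabla u|^2$. Vitali's covering lemma for the
parabolic metric yields
\[
\mathcal P^1(\mathcal S)\le5\varepsilon_0^{-1}\iint_O|\nabla u|^2<\infty .
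\]
In particular $\mathcal S$ has Lebesgue measure zero. We may therefore take $O$ of
arbitrarily small measure, which gives $\mathcal P^1(\mathcal S)=0$.
\end{proof}

\subsection{Proof of the Escauriaza--Seregin--\v{S}ver\'ak criterion}\label{s:ess}

We use the following deterministic fact. It is what is shown, by backward uniqueness
and unique continuation, about the blow-up limit in the proof of
\cite[Theorem 1.4]{ESS}.

\begin{theorem}[Escauriaza, Seregin, \v{S}ver\'ak]\label{t:liou}
Let $V\in L^\infty(-\infty,0;L^3(\R^3))$ and $P\in L^\infty(-\infty,0;L^{3/2}(\R^3))$,
with $\nabla V$ square integrable on bounded sets. Suppose that $(V,P)$ solves the
deterministic unforced Navier--Stokes equations in distributions and satisfies the
local energy inequality. If $V(s)\rightharpoonup0$ as $s\uparrow0$, then $V=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:ess}]
By weak continuity there is $L$ with $\|u(t)\|_{L^3}\le L$ for every
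$t\in[T_1,T_2]$. Fix $z=(t_0,x_0)$ with $T_1<t_0\le T_2$. We take $\gamma=\frac12$,
horizons $T_*\in[t_0,T_2]$, and radii with $r^2<t_0-T_1$.

\textbf{Step 1} (the scaled energy is bounded). Put $Y(r)=r^{-2}\iint_{\Qm_r}|u|^3$.
Since $\|p(t)\|_{L^{3/2}}\le CL^2$, H\"older's inequality gives
\begin{equation}\label{KY}
K(r)\le CL^2\,Y(r)^{1/3}\le CL^3 .
\end{equation}
For a fixed small $\theta$ and all small dyadic $r$, \eqref{decay} now gives
$E(\theta r)^2\le\frac12E(r)^2+CL^3$. Hence $\bar E:=\sup_{r\le1}E(r)$ is finite for
$T_*=T_2$. As $E$ increases with the horizon, $\bar E$ is a bound for all
$T_*\in[t_0,T_2]$.

\textbf{Step 2} (blow-up). Take $T_*=t_0$. For each $R$ and all small $r$,
\[
\sup_{-R^2\le s\le0}\|v_r(s)\|_{L^3(|y|<R)}\le L,\qquad
\|\nabla v_r\|_{L^2((-R^2,0)\times\{|y|<R\})}\le R^{1/2}\bar E .
\]
By \eqref{approxNS}, the functions $s\mapsto\int v_r(s)\cdot\psi$ are uniformly Lipschitz
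up to an error $o(1)$. Along a subsequence of dyadic $r$ they therefore converge
locally uniformly on $(-\infty,0]$ to continuous functions, for all $\psi\in\mathcal T$.

For fixed $s$, every weak limit point of $v_r(s)$ in $L^3_{loc}$ is divergence free and
has norm at most $L$ in $L^3(\R^3)$. Two such limit points have the same curl, so their
difference is harmonic and hence zero. Thus $v_r(s)\rightharpoonup V(s)$ for every
$s\le0$, and the same reasoning shows that $V$ is weakly continuous in $L^3$.

Spatial mollifications of $v_r$ converge pointwise and boundedly. With the gradient
bound, this gives $v_r\to V$ in $L^2$ on bounded subsets of $(-\infty,0]\times\R^3$.
The inequality $\|v\|_{L^4}^4\le\|v\|_{L^3}^2\|v\|_{L^6}^2$ bounds $v_r$ in $L^4$ on such
sets, so the convergence also holds in $L^3$.

Let $P=-\Delta^{-1}\dv\dv(V\otimes V)\in L^\infty_sL^{3/2}$. The distribution
\[
V(s_2)-V(s_1)-\int_{s_1}^{s_2}\big(\Delta V-\dv(V\otimes V)-\nabla P\big)\,ds
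\]
is divergence free, and it is curl free by \eqref{approxNS}. It is thus a harmonic
element of $W^{-2,3}+W^{-1,3/2}$, and vanishes. So $(V,P)$ solves the Navier--Stokes
equations. Since $V\in L^4_{loc}$ and $\nabla V\in L^2_{loc}$, mollification gives the
local energy equality. Finally $V(0)=0$, because $u(t_0)\in L^3$ and
\[
\int_{|y|<R}|v_r(0)|^3=\int_{B(x_0,Rr)}|u(t_0)|^3\to0 .
\]
Theorem \ref{t:liou} gives $V=0$. Hence $Y(r)\to0$ along the subsequence.

\textbf{Step 3} (conclusion). Choose a new $\theta$ with
$C_0\theta\bar E^2\le\varepsilon_1^2/2$. By Step 2 there are arbitrarily small dyadic $r$
for which
\[
C_\theta\big(CL^2Y(r)^{1/3}+r^\delta\bar E^2\big)<\varepsilon_1^2/2
\]
when $T_*=t_0$. Fix one with $r\le\min(r_*,r_1)$. If $t_0<T_2$, the inequality persists
for some $T_*\in(t_0,T_2]$, since $Y(r)$ is continuous in $T_*$. If $t_0=T_2$, we keep
$T_*=T_2$. In both cases \eqref{decay} and \eqref{KY} give
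$E(\theta r)\le\varepsilon_1$. By Proposition \ref{p:eps}, $z$ is regular up to $T_*$,
and therefore up to $T_2$.
\end{proof}

\section{Technical results}\label{s:four}

\subsection{Pathwise bounds on the noise}\label{s:noise}

By \eqref{hyp}, the Gaussian increments $W_t(x)-W_s(y)$ have second moment at most
$2\Lambda^2(|t-s|+T|x-y|^{2\alpha})$. The anisotropic Kolmogorov theorem
\cite[Theorem 1.4.1]{Kun} gives a version such that, for every $\lambda<\frac12$,
\begin{equation}\label{Whol}
|W_t(x)-W_s(y)|\le C^*\big(|t-s|^\lambda+|x-y|^{\alpha/2}\big).
\end{equation}
In particular, for $\epsilon\in(0,1)$ and all small $\rho$, uniformly in $z$,
\begin{equation}\label{drift}
|X_t-x_0|\le\rho^{1-\epsilon}\qquad\text{for }t\in I_\rho .
\end{equation}
We shall also use that, almost surely,
\begin{equation}\label{uhol}
u\in C^{1/3}([0,\tau];H^{-3}).
\end{equation}
This follows as in Step 2 of Subsection \ref{s:exist}, after multiplying the stochastic
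integrand by the indicator of $\{\|u\|_{L^2}\le n\}$ and letting $n\to\infty$.

The path $X$ is not adapted, so we approximate it by adapted ones. Let
$a=\lceil18/\alpha\rceil$. For dyadic $r$, let $\mathbb G_r$ be the set of triples
$(t',x',y')\in[0,T]\times\T\times\T$ whose coordinates are multiples of $r^a$. It has at
most $(T+1)r^{-7a}$ elements. Each of them defines an adapted \emph{frame}
\[
X'_t=y'+W_t(x').
\]
Given $z$ and a path, we round the coordinates of $(t_0,\,x_0,\,x_0-W_{t_0}(x_0))$ down
to an element of $\mathbb G_r$, which we call the grid point of $z$. By \eqref{Whol},
for all small $r$ and uniformly in $z$,
\begin{equation}\label{grid}
0\le t_0-t'\le r^{18},\qquad
|x'-x_0|+|X'_{t'}-x_0|+\sup_t|X'_t-X_t|\le r^5 .
\end{equation}
Stochastic integrals will always be formed for all the deterministic elements of
$\mathbb G_r$, and stopped at $\tau$. The grid point of $z$ is selected only
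afterwards. The next lemma makes this possible.

\begin{lemma}\label{l:mart}
For each dyadic $r$, let $\mathcal M_r$ be a family of continuous local martingales
that start from zero, indexed by $\mathbb G_r$. Almost surely, for every $\epsilon>0$
and all sufficiently small $r$,
\[
|M_t|\le r^{-\epsilon}\big([M]_t^{1/2}+r^5\big)
\]
for all $M\in\mathcal M_r$ and all $t$ such that $[M]_t\le r^{-10}$.
\end{lemma}

\begin{proof}
For $v>0$, the exponential martingale inequality gives
\[
\mathbb P\big(\exists t:\ |M_t|\ge\tfrac12r^{-\epsilon}v^{1/2},\ [M]_t\le v\big)
\le2\exp(-r^{-2\epsilon}/8).
\]
Take $v=4^lr^{10}$ with $0\le l\le10\log_2(1/r)$. The sum of these probabilities over
$l$, $M$ and $r$ is finite. By the Borel--Cantelli lemma, none of the events occurs
when $r$ is small. Given $t$, the least such $v\ge[M]_t$ satisfies
$v^{1/2}\le\max(r^5,2[M]_t^{1/2})$, and the bound follows. It suffices to treat
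rational $\epsilon$.
\end{proof}

We apply this lemma to countably many sequences of families, which are specified in
Subsections \ref{s:decay}--\ref{s:rescale}.

\begin{proof}[Proof of Lemma \ref{l:osc}]
First let $z\in[0,T]\times\T$ be deterministic. Let $O_i$ be $2^i$ times the sum of the
oscillations of $t\mapsto W_t(x_0)$ on the two intervals that make up
$\{4^{-i-1}\le|t-t_0|\le4^{-i}\}$. The $O_i$ are independent, and Brownian scaling gives
$\mathbb Ee^{2O_i}\le e^{C_1}$ with $C_1=C_1(\Lambda)$. Since
$N_j\le1+\sum_{i\ge j}2^{j-i}O_i$,
\[
\sum_{j=1}^nN_j\le n+2\sum_{i\ge1}\min(1,2^{n-i})\,O_i .
\]
By independence and Jensen's inequality,
$\mathbb E\exp\sum_{j\le n}N_j\le e^{n+C_1(n+1)}$. There are at most $(T+1)2^{4an}$
points $z$ whose coordinates are multiples of $2^{-an}$. By Markov's inequality and the
Borel--Cantelli lemma, almost surely
\[
\sum_{j\le n}N_j\le(2+C_1+4a)n
\]
at all these points, for all large $n$. By \eqref{Whol}, rounding an arbitrary $z$ to
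such a point changes each $N_j$ with $j\le n$ by at most $C^*2^{n}2^{-6n}$.
\end{proof}

\subsection{The equations in a moving frame}

Fix a deterministic $(x',y')$, with frame $X'$. We split $\Lk=\Dk+\Rk$, where
\[
\Dk=\xi_k(x')\cdot\nabla,\qquad \Rk=\eta_k\cdot\nabla+A_k,\qquad \eta_k=\xi_k-\xi_k(x').
\]
Since $\Dk$ commutes with $\Pi$,
\[
G_k=\Dk u+H_k,\qquad\text{where}\quad H_k=\Pi F_k,\quad F_k=\Rk u+g_k(u).
\]
A \emph{moving test function} has the form $\phi(t,x)=f(t,x-X'_t)$, with $f$ smooth and
deterministic. We write $\dot\phi(t,x)=(\partial_tf)(t,x-X'_t)$.

\begin{lemma}\label{l:frame}
i) Let $\phi\ge0$ be a moving test function with $\phi(0,\cdot)=0$. Almost surely, for
almost every $t<\tau$,
\begin{equation}\label{mlei}
\begin{split}
\int\phi|u|^2(t)+2\int_0^t\!\!\int\phi|\nabla u|^2\le{}&
\int_0^t\!\!\int\Big(|u|^2(\dot\phi+\Delta\phi)+(|u|^2+2p)\,u\cdot\nabla\phi\Big)\\
&+\int_0^t\mathcal N'\,ds-2\sum_k\int_0^t\langle H_k,\phi u\rangle\,dB^k_s ,
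\end{split}
\end{equation}
where
\begin{equation}\label{Nprime}
\mathcal N'=\sum_k\Big(\langle\Pi\Rk G_k,\phi u\rangle+\langle G_k,\phi H_k\rangle
+\langle H_k,u\,\Dk\phi\rangle\Big).
\end{equation}

ii) Let $\Psi$ be a divergence-free moving test field. On $[0,\tau]$,
\begin{equation}\label{meq}
\begin{split}
d\langle u,\Psi\rangle={}&\big(\langle u,\dot\Psi+\Delta\Psi\rangle
+\langle u\otimes u,\nabla\Psi\rangle\big)\,dt\\
&+\frac12\sum_k\big(\langle G_k,\Rk^*\Psi\rangle+\langle F_k,\Dk\Psi\rangle\big)\,dt
-\sum_k\langle F_k,\Psi\rangle\,dB^k_t,
\end{split}
\end{equation}
where $\Rk^*=-\eta_k\cdot\nabla+A_k^T$.
\end{lemma}

The proof is in Subsection \ref{s:cancel}. Every noise term in \eqref{mlei} and
\eqref{meq} either is of lower order or contains $\eta$, which is small near $x'$.

\subsection{Bounds on the nonlocal terms}\label{s:nonlocal}

\begin{lemma}\label{l:local}
Let $\gamma$ and $\delta$ be as in Proposition \ref{p:decay}. For all small $r$,
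uniformly in $z$ and $T_*$, and for every $x'$ with $|x'-x_0|\le r$, the following
bounds hold in the norm of $L^2(\Qm_r)$:
\begin{align*}
\|G\|+\Big\|\Pi\sum_kA_kG_k\Big\|&\le Cr^{1/2}E_\gamma(r),\\
\|F\|+\|H\|+\big\||\eta||G|\big\|+\sum_{j=1}^3\Big\|\Pi\sum_k\eta_k^jG_k\Big\|
&\le Cr^{1/2+2\delta}E_\gamma(r).
\end{align*}
\end{lemma}

\begin{proof}
For $\kappa\ge0$ put
\[
[f]_\kappa=\sup_{r\le\rho\le1}\rho^{-\kappa}
\Big(\int_{I_r}\int_{B(X_t,\rho)}|f|^2\Big)^{1/2}.
\]
The operator $\Pi$ is bounded on $L^2$, and off the diagonal its kernel is at most
$C|x-y|^{-3}$. Splitting $f$ over dyadic annuli gives
\[
\|\Pi f\|_{L^2(B(x,\rho))}\le C\sum_{j\ge1}2^{-3j/2}\|f\|_{L^2(B(x,2^j\rho))},
\]
also for $\ell^2$-valued $f$. Consequently
\begin{equation}\label{morrey}
[\Pi f]_\kappa\le C_\kappa[f]_\kappa\qquad\text{for }0\le\kappa<\tfrac32 .
\end{equation}

Let $\kappa=\frac12+\gamma$, so that $\kappa+2\delta<\frac32$, and let
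$E_*=r^{-\gamma}E_\gamma(r)\ge1$. Since $\rho^{1/2}e(\rho)\le\rho^\kappa E_*$ for
$\rho\ge r$, and $|I_r|\le2r^2$, we have
\[
[\nabla u]_\kappa\le E_*,\qquad [\,1+|u|\,]_{\kappa+1}\le CE_* .
\]
By \eqref{morrey}, first $[G]_\kappa$ and then $[\Pi\sum_kA_kG_k]_\kappa$ are at most
$CE_*$.

If $t\in I_r$, $x\in B(X_t,\rho)$ and $r\le\rho\le1$, then \eqref{drift} gives
$|x-x'|\le3\rho^{1/2}$. So $|\eta(x)|\le3\Lambda\rho^{2\delta}$ there, and
$[\,|\eta||f|\,]_{\kappa+2\delta}\le C[f]_\kappa$. Since
$|F|\le|\eta||\nabla u|+C(1+|u|)$, we obtain
\[
[F]_{\kappa+2\delta}+[\,|\eta||G|\,]_{\kappa+2\delta}\le CE_* .
\]
By \eqref{morrey}, the same bound holds for $H$ and for $\Pi\sum_k\eta^j_kG_k$. It
remains to take $\rho=r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:flux}]
Up to a function of time, $h=|u|^2+2p$ equals $\Delta^{-1}\dv f$, where
\[
f=\nabla|u|^2-2u\cdot\nabla u,\qquad |f|\le4|u||\nabla u| .
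\]
The kernel of $\Delta^{-1}\dv$ is bounded by $C|x|^{-2}$, and its gradient by
$C|x|^{-3}$. We apply Young's inequality to the part of $f$ in $B(X_t,2r)$, and the
gradient bound to the part in each larger dyadic annulus. This gives
\[
\inf_c\|h-c\|_{L^{6/5}(B(X_t,r))}\le Cr^{1/2}\sum_{j\ge1}2^{-3j}\|f\|_{L^1(B(X_t,2^jr))}.
\]
For $\rho=2^jr$, the norm in $L^2(I_r)$ of $\|f\|_{L^1(B(X_t,\rho))}$ is at most
\[
4\rho\,e(\rho)d(\rho)\le4r\,2^{j(1+2\gamma)}E_\gamma(r)D_\gamma(r).
\]
Since $1+2\gamma<3$, the norm in $L^2(I_r)$ of $\inf_c\|h-c\|_{L^{6/5}(B(X_t,r))}$ is at
most $Cr^{3/2}E_\gamma(r)D_\gamma(r)$. By Sobolev's inequality, that of
$\|u\|_{L^6(B(X_t,r))}$ is at most $Cr^{1/2}e(r)$. H\"older's inequality completes the
proof.
\end{proof}

\subsection{Decay of the local energy}\label{s:decay}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Write $E=E_\gamma(r)$.

\textbf{Step 1} (the test function). Let $\Gamma$ be the heat kernel of $\R^3$. Fix a
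smooth $\chi\ge0$ that is supported in $\{|s|<\frac12,|y|<\frac12\}$ and equals $1$ on
$\{|s|\le\frac14,|y|\le\frac14\}$. For dyadic $\vartheta\in[\theta,\frac18]$, choose a
smooth $\varphi\ge0$, supported in the support of $\chi$, such that
\[
\varphi(s,y)=\vartheta^2\chi(s,y)\,\Gamma(4\vartheta^2-s,y)\qquad\text{for }s\le2\vartheta^2 .
\]
With absolute constants,
\begin{equation}\label{test}
\varphi\ge c\vartheta^{-1}\ \text{ if }|s|\le2\vartheta^2,\ |y|\le2\vartheta;\qquad
|\partial_s\varphi+\Delta\varphi|\le C\vartheta^2\ \text{ if }s\le2\vartheta^2 .
\end{equation}
For each element of $\mathbb G_r$ set
\[
\phi(t,x)=\varphi\Big(\frac{t-t'}{r^2},\frac{x-X'_t}{r}\Big),\qquad
M_t=\sum_k\int_0^t\langle H_k,\phi u\rangle\,dB^k_s,
\]
and apply Lemma \ref{l:mart} to these martingales. Now select the grid point of $z$.
By \eqref{grid}, for small $r$ the function $\phi$ vanishes at $t=0$ and, for
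$t<T_*$, outside $\Qm_r$. Also $\phi\ge c\vartheta^{-1}$ on $\Qm_{\vartheta r}$, and
$|\phi|+r|\nabla\phi|\le C_\theta$.

\textbf{Step 2} (the terms of \eqref{mlei}). Let $t\in I_{\vartheta r}$. By \eqref{test},
the term containing $\dot\phi+\Delta\phi$ is at most $C\vartheta^2r\,e(r)^2$, with $C$
absolute. Since $\int u\cdot\nabla\phi=0$, the flux term is at most $C_\theta rK(r)$.

For the first sum in \eqref{Nprime} we integrate by parts:
\[
\sum_k\langle\Pi\Rk G_k,\phi u\rangle
=-\sum_{j=1}^3\Big\langle\Pi\sum_k\eta^j_kG_k,\partial_j(\phi u)\Big\rangle
+\Big\langle\Pi\sum_kA_kG_k,\phi u\Big\rangle .
\]
The functions $\nabla(\phi u)$, $|u||\nabla\phi|$ and $r^{-1}\phi u$ have norm at most
$C_\theta r^{1/2}E$ in $L^2(\Qm_r)$. Lemma \ref{l:local} therefore gives
\[
\int_0^t|\mathcal N'|\,ds\le C_\theta r^{1+2\delta}E^2 .
\]
The same lemma gives
\[
[M]_t^{1/2}\le C_\theta r^{1/2}e(r)\,\|H\|_{L^2(\Qm_r)}\le C_\theta r^{1+2\delta}E^2\le C^* .
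\]
So Lemma \ref{l:mart} applies with $\epsilon=\delta$. As $E\ge r$, it yields
$|M_t|\le C_\theta r^{1+\delta}E^2$.

We insert these bounds in \eqref{mlei}, take the essential supremum over
$t\in I_{\vartheta r}$, and divide by $r$. The result is
\begin{equation}\label{onestep}
e(\vartheta r)^2\le C\vartheta^2e(r)^2+C_\theta\big(K(r)+r^\delta E^2\big),
\end{equation}
with $C$ absolute.

\textbf{Step 3} (the envelope). We must bound $(\theta r/\rho)^{2\gamma}e(\rho)^2$ for
$\rho\ge\theta r$. If $\rho\ge r/8$, it is at most an absolute multiple of
$\theta^{2\gamma}E^2$. Otherwise choose a dyadic $\vartheta\in[\theta,\frac18]$ with
$\vartheta r/2<\rho\le\vartheta r$. Then the quantity is at most
$8(\theta/\vartheta)^{2\gamma}e(\vartheta r)^2$, and we use \eqref{onestep} and
$\vartheta^{2-2\gamma}\le1$. Since also $(\theta r)^\gamma\le\theta^\gamma E$, this proves
\eqref{decay}.
\end{proof}

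\subsection{H\"older continuity}

\begin{proof}[Proof of Proposition \ref{p:eps}]
\textbf{Step 1} (smallness propagates). Take $\gamma=\frac12$ and fix $\theta$ with
$C_0\theta\le\frac18$. Choose $\varepsilon_1=1/(32C_\theta)$, and
$r_1\le\min(r_*,\frac18)$ with $C_\theta r_1^\delta\le\frac1{16}$. Let $\bar z$ and
$\bar r$ be the point and the radius in the hypothesis. By the continuity of $W$, there
is a neighbourhood $U$ of $\bar z$ in $(\bar r^2,T_*]\times\T$ such that
$\Qm(z,\rho)\subset\Qm(\bar z,2\rho)$ for $z\in U$ and $\rho\ge\bar r$. Hence
$E_{1/2}(z,\bar r)\le2\varepsilon_1$ on $U$. Since $D_{1/2}\le E_{1/2}$, induction in
\eqref{linear} gives
\[
E_{1/2}(z,\theta^l\bar r)\le2^{1-l}\varepsilon_1,\qquad z\in U,\ l\ge0 .
\]
Thus $d(z,\rho)$ is bounded and tends to zero with $\rho$, uniformly on $U$. The same
then holds for $D_{\gamma'}(z,\rho)$, for every $\gamma'\in(0,1)$.

\textbf{Step 2} (almost optimal decay). Let $0<\gamma<\gamma'<1$, and choose a new
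$\theta$ with $2C_0\theta^{2\gamma'}\le\theta^{2\gamma}$. By Step 1 and \eqref{linear},
$E_{\gamma'}(z,\theta r)\le\theta^\gamma E_{\gamma'}(z,r)$ for all $z\in U$ and all small
dyadic $r$. Iterating, we find $e(z,\rho)\le C^*\rho^\gamma$ for all $\rho>0$. Hence
\begin{equation}\label{almost}
E_\gamma(z,\rho)\le C^*\rho^\gamma\qquad\text{for }z\in U,\ \rho>0,\ \gamma\in(0,1).
\end{equation}

\textbf{Step 3} (Littlewood--Paley blocks). For dyadic $r$, let $P_r$ be a smooth
Littlewood--Paley projection onto frequencies of size $1/r$, with real even symbol. We
claim that, for every $\beta<\alpha$,
\begin{equation}\label{block}
|P_ru(z)|\le C^*r^\beta\qquad\text{for }z\in U .
\end{equation}
For a coordinate vector $\mathbf e$ and an element of $\mathbb G_r$, consider the
divergence-free moving test field
\[
\Psi(t)=e^{(t'-t)\Delta}\,\Pi P_r(\mathbf e\,\delta_{X'_t}),\qquad 0\le t\le t',
\]
where $\delta_x$ is the Dirac mass. It satisfies $\dot\Psi+\Delta\Psi=0$ and
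$\langle u(t'),\Psi(t')\rangle=\mathbf e\cdot P_ru(t',X'_{t'})$. Its symbol is smooth and
supported in an annulus, so Poisson summation gives, for all $n$ and for $l=0,1$,
\begin{equation}\label{kernel}
|\nabla^l\Psi(t,x)|\le C_nr^{-3-l}\Big(1+\frac{|x-X'_t|}r+\frac{t'-t}{r^2}\Big)^{-n}.
\end{equation}
Apply Lemma \ref{l:mart} to $M_t=\sum_k\int_0^{t\wedge t'}\langle F_k,\Psi\rangle\,dB^k_s$.
Then select the grid point of $z\in U$ and integrate \eqref{meq} over $[0,t']$.

Fix a small $\epsilon>0$ and put $\rho=r^{1-\epsilon}$. By \eqref{grid} and
\eqref{kernel}, $\Psi$ and $\nabla\Psi$ are smaller than any power of $r$ at $t=0$ and
outside $\Qm_\rho$. As $u$ has finite energy and dissipation, the contributions of these
regions to the deterministic terms and to $[M]^{1/2}$ are at most $C^*r$.

On $\Qm_\rho$ we have $|\eta|\le C\rho^{\alpha-\epsilon}$, by \eqref{drift}. Using
\eqref{almost} with $\gamma=1-\epsilon$ and the first bound of Lemma \ref{l:local}, we
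get in $L^2(\Qm_\rho)$
\[
\rho^{-1}\|1+|u|\|+\|\nabla u\|+\|G\|\le C^*\rho^{3/2-\epsilon},\qquad
\|F\|+\big\||\eta||G|\big\|\le C^*\rho^{3/2+\alpha-2\epsilon}.
\]
Since $|\Qm_\rho|\le C\rho^5$, the contributions of $\Qm_\rho$ are at most $C^*$ times
\begin{align*}
&r^{-4}\rho^{5-2\epsilon}&&\text{for the nonlinear term,}\\
&r^{-4}\rho^{4+\alpha-2\epsilon}+r^{-3}\rho^{4-\epsilon}&&\text{for the drift due to the noise,}\\
&r^{-3}\rho^{3+\alpha-2\epsilon}&&\text{for }[M]_{t'}^{1/2}.
\end{align*}
Each of these powers is at most
$r^{-4}\rho^{4+\alpha-2\epsilon}\le r^{\alpha-7\epsilon}$. With Lemma \ref{l:mart} we
conclude that $|P_ru(t',X'_{t'})|\le C^*r^{\alpha-8\epsilon}$.

Bernstein's inequality and \eqref{uhol} give, on all of $[0,\tau]\times\T$,
\begin{equation}\label{crude}
|P_ru(t,x)-P_ru(s,y)|\le C^*\big(r^{-9/2}|t-s|^{1/3}+r^{-5/2}|x-y|\big).
\end{equation}
By \eqref{grid}, replacing $(t',X'_{t'})$ by $z$ therefore costs at most $C^*r^{3/2}$.
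This proves \eqref{block} for small $r$, and the finitely many other blocks are bounded.

\textbf{Step 4} (summation). For each $t$, the difference between $u(t)$ and
$\sum_rP_ru(t)$ is a trigonometric polynomial of fixed degree. By \eqref{uhol} it is
H\"older continuous in $t$. Using \eqref{block} for small $r$ and \eqref{crude} for the
other $r$, we see that the sum is H\"older continuous on $U$.

Finally, $\nabla P_ru$ is the convolution of $P_ru$ with a kernel bounded by
$C_nr^{-4}(1+|x|/r)^{-n}$, and $|P_ru|\le C^*r^{-3/2}$ everywhere. So \eqref{block} gives
$|\nabla P_ru|\le C^*r^{\beta-1}$ on a smaller product neighbourhood of $\bar z$, which
does not depend on $\beta$. There, for $0<\beta<\alpha$,
\[
\sum_r|P_ru(t,x)-P_ru(t,y)|\le C^*\sum_r\min\big(r^\beta,r^{\beta-1}|x-y|\big)
\le C^*|x-y|^\beta .\qedhere
\]
\end{proof}

\subsection{Rescaled solutions}\label{s:rescale}

\begin{proof}[Proof of Lemma \ref{l:rescale}]
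Take $\gamma=\frac12$. Let $R$ be any integer such that $\psi$ is supported in
$\{|y|<R\}$. For $r<1/(2R)$ and each element of $\mathbb G_r$ put
\[
\Psi(t,x)=r^{-2}\psi\Big(\frac{x-X'_t}r\Big),\qquad
M_t=\sum_k\int_0^t1_{\{s\ge t'-R^2r^2\}}\langle F_k,\Psi\rangle\,dB^k_s .
\]
Apply Lemma \ref{l:mart} and select the grid point of $z$. For
$t'-R^2r^2\le t<t_0$, the field $\Psi$ is supported in $\Qm_{(R+1)r}$. On this time
interval, with $C$ now depending also on $\psi$ and $R$,
\[
\|\Psi\|_{L^\infty_tL^2}+\|\nabla\Psi\|_{L^2_tL^2}+r^{-1}\|\Psi\|_{L^2_tL^2}\le Cr^{-1/2}.
\]
We use Lemma \ref{l:local} at radius $(R+1)r$, where $E_{1/2}$ is bounded by
hypothesis. It shows that the drift in the second line of \eqref{meq} has $L^1$ norm at
most $C^*r^{2\delta}$ on this interval, and that $[M]_{t_0}^{1/2}\le C^*r^{2\delta}$.
Hence $\sup_{t\le t_0}|M_t|\le C^*r^\delta$.

Now integrate \eqref{meq} between $t_0+r^2s_1$ and $t_0+r^2s_2$, where
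$-R^2\le s_1\le s_2\le0$, and change variables. We obtain \eqref{approxNS}, except that
the argument of $\psi$ is shifted by $(X_t-X'_t)/r$. This shift is at most $r^4$, and
$v_r(s)$ is locally bounded in $L^2$, uniformly in $r$ and $s\in[-R^2,0]$. Removing it
therefore changes each term by $o(1)$.
\end{proof}

\subsection{The cancellation identities}\label{s:cancel}

\begin{proof}[Proof of \eqref{canc1} and \eqref{canc2}]
We have $\sum_k\Pi\Lk G_k=\sum_k\Lk G_k-\nabla\varpi$, and
$-\langle\nabla\varpi,\phi u\rangle=\int\varpi\,u\cdot\nabla\phi$. From
$\Lk^*=-\Lk+S_k$ we get
\[
\langle\Lk G_k,\phi u\rangle=-\langle G_k,\phi\Lk u\rangle
-\langle G_k,(\xi_k\cdot\nabla\phi)u\rangle+\langle G_k,\phi S_ku\rangle .
\]
The first term on the right combines with the quadratic variation. Indeed,
$G_k-\Lk u=g_k(u)-\nabla q_k$ and $\dv G_k=0$, so
\[
\langle G_k,\phi G_k\rangle-\langle G_k,\phi\Lk u\rangle
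=\langle G_k,\phi g_k(u)\rangle+\langle G_k,q_k\nabla\phi\rangle .
\]
Adding these equalities gives \eqref{canc1}. For \eqref{canc2}, insert
$G_k=\xi_k\cdot\nabla u+A_ku+g_k(u)-\nabla q_k$ and integrate the first and last terms
by parts.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:frame}]
\textbf{Step 1} (product rule). A moving test function satisfies
\[
d\phi=\Big(\dot\phi+\frac12\sum_k\Dk^2\phi\Big)dt-\sum_k\Dk\phi\,dB^k_t .
\]
Expand $\phi=\sum_n\phi_n(t)e^{2\pi in\cdot x}$. The coefficients $\phi_n$ are continuous
semimartingales. They decay faster than any power of $|n|$, and so do their drift and
diffusion coefficients. The right side of \eqref{lei}, written for $e^{2\pi in\cdot x}$,
is a right-continuous semimartingale $Z_n$ whose terms grow at most polynomially in
$|n|$. It equals $\int e^{2\pi in\cdot x}|u(t)|^2$ for almost every $t$, so the two may
be interchanged in integrals against $dt$ and $dB^k_t$.

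Apply It\^o's product rule to $\phi_nZ_n$, sum over $n$, and discard
$\int\phi\,d\mu\ge0$. We obtain \eqref{mlei}, with stochastic integrand
\[
-2\langle G_k,\phi u\rangle-\int|u|^2\Dk\phi=-2\langle H_k,\phi u\rangle
\]
and with
\[
\mathcal N'=\mathcal N(u;\phi)
+\sum_k\Big(\frac12\int|u|^2\Dk^2\phi+2\langle G_k,u\,\Dk\phi\rangle\Big).
\]
The last term is the covariation of the two factors.

\textbf{Step 2} (cancellation). In \eqref{defN} write
$\Pi\Lk G_k=\Dk G_k+\Pi\Rk G_k$. Integration by parts gives
\begin{align*}
\langle\Dk G_k,\phi u\rangle+\langle G_k,\phi G_k\rangle
&=\langle G_k,\phi H_k\rangle-\langle G_k,u\,\Dk\phi\rangle,\\
\frac12\int|u|^2\Dk^2\phi&=-\langle\Dk u,u\,\Dk\phi\rangle .
\end{align*}
The terms containing $\Dk\phi$ add up to $\langle H_k,u\,\Dk\phi\rangle$. This proves
\eqref{Nprime}, and hence i).

\textbf{Step 3} (the momentum equation). We apply the same product rule to
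\eqref{ito}. The stochastic integrand of $\langle u,\Psi\rangle$ is
$-\langle G_k,\Psi\rangle-\langle u,\Dk\Psi\rangle=-\langle H_k,\Psi\rangle$. The $k$-th
noise term of its drift is
\[
\frac12\langle G_k,(\Rk^*-\Dk)\Psi\rangle+\frac12\langle u,\Dk^2\Psi\rangle
+\langle G_k,\Dk\Psi\rangle
=\frac12\langle G_k,\Rk^*\Psi\rangle+\frac12\langle H_k,\Dk\Psi\rangle .
\]
Since $\Psi$ and $\Dk\Psi$ are divergence free, $H_k$ may be replaced by $F_k$ in both
expressions. This gives \eqref{meq}.
\end{proof}

\end{document}
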